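# Quantum inflation is complete for the triangle network, but not in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum inflation is a hierarchy of semidefinite tests for correlations in networks with independent sources. Whether it is complete has been open, even for the triangle network. We prove that it is complete for the triangle and incomplete for the four-party network $K_4$, and we determine exactly the graphs on which it is complete. When any two parties share at most one source, we show that its limit is the set of correlations obtainable with fermionic sources. One extra family of constraints then gives a complete hierarchy for ordinary quantum correlations on all such networks. The proof uses Neretin's multiplication of double cosets to turn a solution of the hierarchy into a tensor category.

## 1. The problem and the results

### Networks

A *network* consists of finite sets $V$ of parties and $S$ of sources, and a nonempty set $S_v\subset S$ of sources received by each party $v$. It is *linear* if two distinct parties share at most one source. A simple graph without isolated vertices is a linear network, with vertices as parties and edges as sources. Each party has finitely many inputs $x_v$ and outputs $a_v$.

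A correlation $p$ is *quantum*, written $p\in\mathcal Q$, if there are

- Hilbert spaces $K_s$ with unit vectors $\psi_s$,
- von Neumann algebras $M_{s,v}\subset B(K_s)$, for $s\in S_v$, that commute for different $v$, and
- POVMs $E^v_{a_v|x_v}\in\overline\bigotimes_{s\in S_v}M_{s,v}$,

such that
$$p(a|x)=\Big\langle\psi,\prod_vE^v_{a_v|x_v}\psi\Big\rangle,\qquad \psi=\bigotimes_s\psi_s.\tag{1}$$

This is the commuting-operator ("mixed") model of [LG, XKR]. In finite dimensions it is the usual tensor-product model. If tensor products between parties are required in all dimensions, no computable complete hierarchy exists, even for one source [JNVWY].

### The hierarchy

Let $\Lambda=S\times\mathbb N$ be the set of copies of sources. Let $\Gamma$ be the group of finitely supported permutations of $\Lambda$ that preserve each $\{s\}\times\mathbb N$.

For each party $v$, input $x$ and $i\in\mathbb N^{S_v}$, introduce a projective measurement $(e^{v,i}_{a|x})_a$ with *support* $\{(s,i_s):s\in S_v\}$. Two generators commute if they belong to different parties or have disjoint supports. Let $\mathfrak A$ be the resulting universal unital C\*-algebra. A polynomial is *supported in* $Y\subset\Lambda$ if it can be written using generators with supports in $Y$. Put
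$$f^{(n)}_{a|x}=\prod_v e^{v,(n,\dots,n)}_{a_v|x_v}.$$
An *inflation state* for $p$ is a $\Gamma$-invariant state $\omega$ on $\mathfrak A$ such that, for all $n$,
$$\omega\big(f^{(1)}_{a^1|x^1}\cdots f^{(n)}_{a^n|x^n}\big)=\prod_{k=1}^np(a^k|x^k).$$

The quantum inflation hierarchy of Wolfe et al. [W] truncates these conditions to finitely many copies and bounded degree. Each level is a semidefinite program. By the standard compactness argument [NPA, PNA], $p$ passes every level if and only if it has an inflation state. Write $\mathcal I$ for the set of such $p$. The hierarchy is *complete* if $\mathcal I=\mathcal Q$.

### What was known

- Classical inflation is complete (Navascués and Wolfe [NW]).
- Ligthart, Gachechiladze and Gross [LGG] state the quantum problem, with the triangle as their guiding example. They prove convergence of a modified hierarchy that bounds Schmidt ranks and operator norms. Its levels are not outer approximations of $\mathcal Q$.
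- The bilocal network was settled by Ligthart and Gross [LG]; see also Renou, Xu and Ligthart [RXL].
- The best previous result is due to Xu, Klep and Renou [XKR]. They prove completeness when the source–party incidence graph is a tree. They also characterize networks whose cycles can be broken at classical sources, and describe the general case as a major open question.

### What is new

A *tripod* in a graph is a vertex with three incident edges, any two of which lie on a common chordless cycle. Triangles count as chordless.

**Theorem 1.** *Quantum inflation is complete for the triangle. More generally, on a simple graph, $\mathcal I=\mathcal Q$ holds for all input and output sets if and only if the graph has no tripod. In particular, the hierarchy is complete on every ring, and incomplete on $K_4$ and $K_{2,3}$.*

To describe the limit we use $\mathbb Z_2$-graded Hilbert spaces, with the flip $\xi\otimes\eta\mapsto(-1)^{|\xi||\eta|}\eta\otimes\xi$. An even operator $T$ on $K_I=\bigotimes_{s\in I}K_s$ extends to an operator $\hat T$ on $K_S$: flip the factors in $I$ to the front, apply $T\otimes1$, and flip back.

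A *fermionic model* consists of graded spaces $K_s$, even unit vectors $\psi_s$, and even POVMs $E^v$ on $K_{S_v}$ whose extensions commute for different $v$. Let $\mathcal F$ be the set of correlations (1) obtained from these extensions.

**Theorem 2.** *On every linear network, $\mathcal I=\mathcal F$.*

Fermions can be excluded by extra constraints. Take a polynomial $b$ with coefficients in $\mathbb Q[i]$, supported in a finite set partitioned as $\{\lambda\}\sqcup L\sqcup R$. Choose pairwise disjoint $\Gamma$-translates $\lambda_1,\lambda_2,L_1,L_2,R_1,\dots,R_4$ of the three parts. Let $b_{ijk}$ be the copy of $b$ on $\lambda_i,L_j,R_k$, and let $w$ be the self-adjoint part of
$$b_{123}^*\,b_{214}^*\,b_{111}\,b_{222}.$$
For each such $w$, require
$$\omega(z^*wz)\ge0\quad\text{for all polynomials $z$ supported away from these translates.}\tag{2}$$
After truncation, (2) is a linear matrix inequality. Enumerate the $w$'s and impose the first $n$ at level $n$, as far as the degrees and copies allow. By the same compactness argument, the correlations passing every level are those with an inflation state satisfying (2). Call this set $\mathcal I^+$.

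**Theorem 3.** *On every linear network, $\mathcal I^+=\mathcal Q$. Thus $\mathcal Q$ is compact and has a complete semidefinite hierarchy, with no bound on dimension or Schmidt rank.*

Theorems 2 and 3 allow multipartite sources. We do not treat networks in which two parties share several sources.

Theorems 1 and 2 also classify the graphs on which fermions produce more correlations than ordinary quantum systems. The first such separation is due to Moradi Kalarde et al. [MK]. It uses a wiring hidden from the parties, whereas ours holds in one fixed network.

### Method

Neretin [N], following Ismagilov and Olshanski, multiplies double cosets of the infinite tri-symmetric group by moving the unmarked indices of one factor far away. These moves converge weakly to the projection onto fixed vectors. Every unitary representation therefore gives a representation of a category of diagrams. His examples come from tensor products and super-tensor products.

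We apply this idea to an inflation state, decorating the diagrams with measurement operators (§3). The resulting category need not have duals. The main step shows that the part without duals can be discarded without changing $p$ (§4). The Doplicher–Roberts theorem then realizes the remainder in a super-tensor product (§5). Sections 6 and 7 decide when the grading can be removed.

All networks below are linear.

## 2. The easy inclusions

**Lemma 4.**

(a) *$\mathcal Q$ is the set of correlations of fermionic models with trivial gradings.*

(b) *The measurements in a fermionic model can be made projective, keeping trivial gradings trivial.*

(c) *$\mathcal F\subset\mathcal I$ and $\mathcal Q\subset\mathcal I^+$.*

*Proof.* (a) Given a trivially graded model, let $M_{s,v}$ be generated by the operators on $K_s$ obtained from the $E^v$ by taking matrix elements in the other factors. Parties $v\ne v'$ sharing $s$ share nothing else. Taking matrix elements of $[\hat E^v,\hat E^{v'}]=0$ therefore shows that $M_{s,v}$ and $M_{s,v'}$ commute. Each $E^v$ commutes with all the commutants $M_{s,v}'$. By the commutation theorem for tensor products, it lies in $\overline\bigotimes_s M_{s,v}$. The converse is clear.

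(b) If $v$ has $m$ outputs, add to one of its sources an even ancilla $\mathbb C^{m+1}$ in the state $|0\rangle$. For a POVM $(E_a)$ of $v$, put
$$R=|0\rangle\otimes1-\sum_{a=1}^m|a\rangle\otimes E_a^{1/2}.$$
Since $R^*R=2$, the operator $1-RR^*$ is unitary. It sends $|0\rangle\otimes\xi$ to $\sum_a|a\rangle\otimes E_a^{1/2}\xi$. Conjugate the basis measurement of the ancilla by this unitary, counting $0$ as output $1$. The matrix entries of the new projections lie in the C\*-algebra generated by the $E_a$, so different parties still commute.

(c) Take a projective model and represent the generators on the graded tensor product of $n$ copies of each source. Generators with disjoint supports commute because they are even. Overlapping generators of different parties form a copy of the original pair, by linearity of the network, so they also commute. Permutations of copies fix the even product vector. These vector states are consistent in $n$ and define an inflation state.

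Now suppose that the gradings are trivial. Then $\omega(z^*wz)=\omega(z^*z)\omega(w)$. Let $c=\langle\psi_R|\,b\,|\psi_\lambda\psi_L\psi_R\rangle\in K_\lambda\otimes K_L$, and let $\rho$ be the partial trace of $|c\rangle\langle c|$ over $K_L$. Then $\omega(w)=\operatorname{Tr}\rho^2\ge0$. ∎

## 3. From an inflation state to a category

Let $\omega$ be a $\Gamma$-invariant state, with GNS representation $(H,\pi,\Omega)$ and unitary action $U$ of $\Gamma$. For finite $Y\subset\Lambda$, let $\Gamma(Y)$ be the pointwise stabilizer of $Y$. Let $H(Y)$ be its space of fixed vectors and $\Pi(Y)$ the projection onto $H(Y)$. A polynomial supported in $Y$ preserves $H(Y)$.

The next lemma is the "weak zero" argument of [N].

**Lemma 5.** $\Pi(Y')\Pi(Y)=\Pi(Y\cap Y')$.

*Proof.* Put $Z=Y\cap Y'$. Choose $g_n\in\Gamma(Y')$ such that the sets $g_n(Y\setminus Z)$ are pairwise disjoint, and let $\xi\in H(Y)$. Each element of $\Gamma(Z)$ fixes $g_nY$ pointwise for large $n$. Hence every weak cluster point of $U(g_n)\xi$ lies in $H(Z)$. Since $\Pi(Z)U(g_n)\xi=\Pi(Z)\xi$, the sequence converges weakly to $\Pi(Z)\xi$. Therefore $\Pi(Y')\xi=\Pi(Y')U(g_n)\xi\to\Pi(Z)\xi$. ∎

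We also need a de Finetti step, as in [NW, LGG].

**Lemma 6.** *If $p\in\mathcal I$, there is an invariant state $\omega$ with $\omega(f^{(1)}_{a|x})=p(a|x)$ and*
$$\Pi(Y)\pi(b)\Pi(Y)=\omega(b)\Pi(Y)\tag{3}$$
*for every polynomial $b$ supported away from $Y$. If $p\in\mathcal I^+$, the state can be chosen to satisfy (2).*

*Proof.* For an invariant state put
$$\Delta(\omega)=\sum_{a,x}\omega\Big(\big(f^{(1)}_{a|x}-p(a|x)\big)\big(f^{(2)}_{a|x}-p(a|x)\big)\Big).$$
By Lemma 5,
$$\Delta(\omega)=\sum_{a,x}\big\|\Pi(\varnothing)\,\pi\big(f^{(1)}_{a|x}-p(a|x)\big)\Omega\big\|^2\ge\sum_{a,x}\big|\omega(f^{(1)}_{a|x})-p(a|x)\big|^2.$$
So $\{\Delta=0\}$ is a closed face of the set of invariant states. It contains every inflation state for $p$.

For a polynomial $b$, choose $g_n\in\Gamma$ that move its support eventually off every finite set. Let $b_\infty$ be a weak cluster point of $\pi(g_nb)$. It lies in the centre of $\pi(\mathfrak A)''$ and commutes with $U(\Gamma)$.

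The invariant states satisfying (2) also form a closed face. Indeed, if $\omega$ satisfies (2), then $w_\infty\ge0$. An invariant state $\omega'$ dominated by a multiple of $\omega$ has the form $\langle\Omega,T\pi(\cdot)\Omega\rangle$ with $0\le T\in\pi(\mathfrak A)'$. For $z$ as in (2), invariance of $\omega'$ gives
$$\omega'(z^*wz)=\langle\pi(z)\Omega,Tw_\infty\pi(z)\Omega\rangle\ge0.$$

Choose an extreme point $\omega$ of the first face, or of the intersection of the two faces if $p\in\mathcal I^+$. It is an extreme invariant state, so the commutant of $\pi(\mathfrak A)\cup U(\Gamma)$ is trivial. Thus $b_\infty=\omega(b)1$. Taking all $g_n$ in $\Gamma(Y)$ gives (3). ∎

Fix such a state.

**Diagrams.** Let $I$ be a finite word in the alphabet $S$. A *marking* of $I$ is an injection $\alpha$ from its positions to $\Lambda$ that sends each position with letter $s$ into $\{s\}\times\mathbb N$. The group $\Gamma$ is transitive on markings, and the stabilizer of $\alpha$ acts trivially on $H(\operatorname{im}\alpha)$. Hence there are a Hilbert space $H_I$ and isometries
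$$u_\alpha:H_I\to H,\qquad \operatorname{ran}u_\alpha=H(\operatorname{im}\alpha),\qquad u_{g\alpha}=U(g)u_\alpha.$$

A *diagram* $I\to J$ is a triple $d=(\beta,b,\alpha)$, taken up to the action of $\Gamma$. Here $\alpha$ marks $I$, $\beta$ marks $J$, and $b$ is a polynomial. A *support* of $d$ is a finite set that supports $b$ and contains the images of both markings. Juxtaposition denotes concatenation of words or markings. Define
$$\begin{aligned}
(\gamma,b',\beta)\circ(\beta,b,\alpha)&=(\gamma,b'b,\alpha),\\
(\beta,b,\alpha)\otimes(\beta',b',\alpha')&=(\beta\beta',bb',\alpha\alpha'),\\
(\beta,b,\alpha)^*&=(\alpha,b^*,\beta).
\end{aligned}$$
In the first line, choose representatives whose supports meet exactly in $\operatorname{im}\beta$. This is Neretin's rule. In the second line, choose disjoint supports.

These operations make the diagrams a symmetric monoidal category with involution. The identities are $(\alpha,1,\alpha)$ and the symmetries are $(\alpha'\alpha,1,\alpha\alpha')$. The interchange law holds because polynomials with disjoint supports commute.

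**Operators.** For each word $K$, choose a marking $\kappa$ avoiding a support of $d$, and put
$$d_K=u_{\beta\kappa}^*\,\pi(b)\,u_{\alpha\kappa}:H_{IK}\to H_{JK}.$$
This is independent of the choices. Also $\|d_K\|\le\|b\|$ and $(d^*)_K=(d_K)^*$.

We claim that $d'_Kd_K=(d'\circ d)_K$. Let the supports $Y,Y'$ meet in $\operatorname{im}\beta$, and let $\kappa$ avoid both. By Lemma 5, the middle factor of $d'_Kd_K$ is
$$u_{\beta\kappa}u_{\beta\kappa}^*=\Pi(Y'\cup\operatorname{im}\kappa)\,\Pi(Y\cup\operatorname{im}\kappa).$$
The right projection is absorbed by $\pi(b)u_{\alpha\kappa}$, and the left one by $u_{\gamma\kappa}^*\pi(b')$. This proves the claim.

Identify $d$ with the operator $\bigoplus_Kd_K$. Let $\operatorname{Hom}(I,J)$ be the $\sigma$-weakly closed linear span of these operators. For $T$ in this space, define $(T\otimes1_L)_K=T_{LK}$. Define $1_L\otimes T$ by conjugating with symmetries, and put $T\otimes T'=(T\otimes1)(1\otimes T')$.

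These operations agree with those on diagrams and are $\sigma$-weakly continuous in each variable. The symmetric monoidal axioms therefore extend, one variable at a time. By (3), the empty word $\mathbf 1$ has $\operatorname{End}(\mathbf 1)=\mathbb C$.

Adjoin finite direct sums and images of projections. We obtain a symmetric monoidal W\*-category $\mathcal C$, with unitary symmetry, separately normal tensor product, and $\operatorname{End}(\mathbf 1)=\mathbb C$. In particular, spectral projections and polar decompositions are available.

**The model inside $\mathcal C$.** Let $X_s$ be the one-letter word $s$, and let $X_I=\bigotimes_{s\in I}X_s$. A hat again denotes extension from $X_I$ to $X_S$. Using markings $\alpha$ by first copies, put
$$\psi_s=(\alpha,1,\varnothing):\mathbf 1\to X_s,\qquad A^v_{a|x}=(\alpha,e^{v,(1,\dots,1)}_{a|x},\alpha)\in\operatorname{End}(X_{S_v}).$$
The $\psi_s$ are isometries. The $A^v$ are projective measurements whose extensions commute for different $v$. With $\psi=\bigotimes_s\psi_s$,
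$$\psi^*\prod_v\hat A^v_{a_v|x_v}\,\psi=p(a|x).\tag{4}$$

## 4. Discarding the part without duals

Call an object $D$ of $\mathcal C$ *finite* if it has a dual $D^\vee$. Finite objects are closed under sums, tensor products, duals and subobjects. *Bending* a finite factor means applying the natural bijection
$$\operatorname{Hom}(D\otimes X,Y)\cong\operatorname{Hom}(X,D^\vee\otimes Y)$$
or its inverse.

By polar decomposition, the range of a morphism with finite domain is finite. The projections in $\operatorname{End}(X)$ with finite image therefore form a directed set. Let $P(X)$ be their supremum, and put $Q(X)=1-P(X)$. Then $Q(X)g=0$ for every $g:D\to X$ with $D$ finite.

**Lemma 7.**

(a) *$TP(X)=P(Y)T$ for every $T:X\to Y$.*

(b) *$P(D\otimes X)=1_D\otimes P(X)$ if $D$ is finite.*

(c) *Let $D,D'$ be finite, $c:D\to X\otimes Y$ and $m:Z\otimes X\to D'$. Then the "zigzag" $z=(m\otimes1_Y)(1_Z\otimes c)$ satisfies $z\,(Q(Z)\otimes1_D)=0$.*

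*Proof.* (a) We have $Q(Y)Tg=0$ for every $g$ with finite domain, so $Q(Y)TP(X)=0$. Apply the same argument to $T^*$.

(b) By normality, $1_D\otimes P(X)$ is a supremum of projections with finite image. Conversely, let $g:D'\to D\otimes X$ have finite domain. Bending $D$ shows that $(1_D\otimes Q(X))g=0$.

(c) By bending and (b), we may assume $D=D'=\mathbf 1$. Fix $\varepsilon>0$, and let $\iota:W\to Z$ be an isometry onto the spectral projection of $z^*z$ for $[\varepsilon,\infty)$. It suffices to show that $W$ is finite.

There is $h:Y\to W$ with $hz\iota=1_W$. Put $c_0=(1_X\otimes h)c$ and $m_0=m(\iota\otimes1_X)$. Then
$$(m_0\otimes1_W)(1_W\otimes c_0)=1_W.$$
Let $t=(1_X\otimes m_0)(c_0\otimes1_X)$. The displayed identity gives $(t\otimes1_W)c_0=c_0$, and hence $t^2=t$.

Let $j$ be an isometry onto the range of $t$, and put $k=j^*t$. Then $jk=t$ and $kj=1$. The morphisms $(k\otimes1_W)c_0$ and $m_0(1_W\otimes j)$ satisfy both duality identities. The first follows from $(t\otimes1_W)c_0=c_0$, and the second is $ktj=1$. So $W$ is finite. ∎

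Write $P_s=P(X_s)$ and $Q_s=Q(X_s)$. A set as subscript denotes a tensor product, as in $P_I=\bigotimes_{s\in I}P_s$. Put $P=P_S$. Note that $P_I$ may be smaller than $P(X_I)$, so $P$ need not commute with the measurements.

**Proposition 8.** *Let $A_v\in\operatorname{End}(X_{S_v})$ have pairwise commuting extensions. Then, in any order of the factors,*
$$P\Big(\prod_v\hat A_v\Big)P=\prod_v\big(P\hat A_vP\big).$$

*Proof.* We omit hats, identity factors and symmetries. Fix $v$, and put $A=A_v$, $I=S_v$ and $R=S\setminus I$. Let $B$ be a product of operators of other parties. By induction it suffices to show $PABP=PAPBP$.

Fix isometries $\iota_s:D_s\to X_s$ with $D_s$ finite. The projections $\iota_S\iota_S^*$ increase to $P$, and $P_R$ commutes with $A$. It is therefore enough to prove
$$\iota_I^*A(1-P_I)\,G=0,\qquad\text{where }G=\iota_R^*B\,\iota_S:D_S\to X_I\otimes D_R.\tag{5}$$

*Step 1: the range of $G$.* Since the network is linear, $B=B_0\prod_{k\in I}B_k$, where $B_0$ acts on $R$ and $B_k$ acts on $\{k\}\cup R$. These factors commute with each other and with $A$. Put
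$$\tau_k=\iota_R^*B_k\,\iota_k:D_k\otimes X_R\to X_k\otimes D_R.$$
Bend the output $D_R$ of $Q_k\tau_k$ into an input. Let $r_k\in\operatorname{End}(X_k)$ be the range projection of the result. Then $r_kQ_k\tau_k=Q_k\tau_k$.

Write $B=B_kB'$, where $B'$ does not act on $k$. Then $G=\tau_kB'\iota_{S\setminus k}$, so $Q_kG=r_kQ_kG$. Also
$$1-P_I=\sum_{\varnothing\ne T\subset I}Q_TP_{I\setminus T}.$$
Hence (5) follows if we show, for each nonempty $T\subset I$, that
$$\iota_I^*A\,r_TP_{I\setminus T}=0.\tag{6}$$

*Step 2: proof of (6).* Give each $k\in T$ its own copy $R_k$ of the tensor factors in $R$, and let $B_k$ and $\tau_k$ act on that copy. Each $B_k$ still commutes with $A$. Let $j:D'\to X_{I\setminus T}$ have finite domain, and consider
$$M=\iota_I^*A\Big(\bigotimes_{k\in T}\tau_k\otimes j\Big).$$
Commuting $A$ past the $B_k$ gives
$$M=\Big(\bigotimes_{k\in T}m_k\otimes\iota_{I\setminus T}^*\Big)(c\otimes1),\qquad c=A(\iota_T\otimes j),\quad m_k=(\iota_k\otimes\iota_{R_k})^*B_k.$$
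Here $c$ has finite domain and $m_k$ has finite codomain. They are joined along $X_k$, and the other input of $m_k$ is $X_{R_k}$. Lemma 7(c) gives $M\,Q(X_{R_k})=0$ for each $k\in T$.

By Lemma 7(a) and (b), $Q_k\tau_k=\tau_k\,Q(X_{R_k})$. Since $T$ is nonempty,
$$\iota_I^*A\Big(\bigotimes_{k\in T}Q_k\tau_k\otimes j\Big)=M\prod_{k\in T}Q(X_{R_k})=0.$$

Now bend the outputs $D_{R_k}$. If $N(g\otimes1)=0$ and $r$ is the range projection of $g$, then $N(r\otimes1)=0$ by normality. Apply this to one $k$ at a time. Finally, let the range of $j$ increase to $P_{I\setminus T}$. This gives (6). ∎

## 5. Proofs of Theorems 2 and 3

We use the following published result.

**Doplicher–Roberts theorem** ([DR]; see [Mü] for this graded form). *Let $\mathcal D$ be a symmetric monoidal C\*-category with unitary symmetry, duals, finite direct sums, subobjects, and $\operatorname{End}(\mathbf 1)=\mathbb C$. Then there are a compact group and a central element $k$ with $k^2=1$ such that $\mathcal D$ is equivalent, as a symmetric monoidal $*$-category, to the category of finite-dimensional unitary representations of the group. The representations are graded by the action of $k$, and the symmetry is the graded flip.*

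Apply this to the finite objects of $\mathcal C$. Forgetting the group action gives a symmetric monoidal $*$-functor $\Phi$ to finite-dimensional graded Hilbert spaces.

**Proof of Theorem 2.** By Lemma 4 we need only show $\mathcal I\subset\mathcal F$.

Let $K_s$ be the Hilbert direct limit of the spaces $\Phi(D)$ over the finite subobjects $\iota:D\to X_s$. Write $\tilde\iota:\Phi(D)\to K_s$ for the inclusions. For $T\in\operatorname{End}(X_I)$, define an operator $\tilde T$ on $K_I$ by
$$\tilde\iota^{\,*}\,\tilde T\,\tilde\jmath=\Phi(\iota^*Tj),$$
where $\iota$ and $j$ run over tensor products of such inclusions. The right sides are compatible and have norm at most $\|T\|$, so $\tilde T$ exists and is even.

The map $T\mapsto\tilde T$ is linear, unital and positive. It commutes with extension to $S$, because $\Phi$ is symmetric monoidal. For $T,T'\in\operatorname{End}(X_S)$ we have
$$(PTP)^\sim=\tilde T,\qquad (TPT')^\sim=\tilde T\,\tilde T'.$$
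The first identity is immediate. For the second, let $jj^*$ increase to $P$ in $\iota^*Tjj^*T'\iota$. This net lies in a finite-dimensional endomorphism algebra, so $\Phi$ preserves its limit. At the same time $\tilde\jmath\,\tilde\jmath^{\,*}$ increases to $1$.

Put $E^v=\tilde A^v$. These are even POVMs. By Proposition 8, for any set of distinct parties in any order,
$$\prod_v\hat E^v_{a_v|x_v}=\Big(\prod_v\hat A^v_{a_v|x_v}\Big)^{\sim}.$$
In particular, different parties commute.

Since $\mathbf 1$ is finite, the isometry $\psi_s:\mathbf 1\to X_s$ gives an even unit vector in $K_s$. Equation (4) now becomes (1). Thus $p\in\mathcal F$. ∎

**Proof of Theorem 3.** Let $p\in\mathcal I^+$, and choose $\omega$ in Lemma 6 satisfying (2). By Lemma 4 it suffices to show that the spaces $K_s$ just constructed are purely even.

For $c:\mathbf 1\to X\otimes Y$, let $\sigma$ exchange the two copies of $X$ in $(X\otimes Y)^{\otimes2}$, and put
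$$\theta(c)=(c\otimes c)^*\,\sigma\,(c\otimes c)\in\mathbb R.$$
Suppose that $X=X_s$, that $Y$ is a word, and that $c=(\beta,b,\varnothing)$ is a diagram with coefficients in $\mathbb Q[i]$. Let $\lambda$ be its first marked point, $L$ the other marked points, and $R$ the rest of its support. The composition rule gives $\theta(c)=\omega(w)\ge0$.

The space $\operatorname{Hom}(\mathbf 1,X_s\otimes Y)$ is a Hilbert space with inner product $c^*c'$. The diagrams form a weakly dense linear subspace, which is therefore norm dense. Since $\theta$ is norm continuous, $\theta\ge0$ on the whole space.

Let $D$ be a simple finite subobject of $X_s$. Then $\Phi(D)$ and $\Phi(D^\vee)$ are both purely even or both purely odd. The simple object $D^\vee$ embeds in a finite sum of words, and hence in a single word $Y$. So a nonzero $c:\mathbf 1\to D\otimes D^\vee$ has $\theta(c)\ge0$.

If $\Phi(D)$ were odd, exchanging the first and third of the four factors would carry the sign $(-1)^3$. Then $\theta(c)=-\operatorname{Tr}\rho^2<0$, where $\rho$ is the partial trace of $|\Phi(c)\rangle\langle\Phi(c)|$. Hence $\Phi(D)$ is even. Every finite object is a sum of simple ones, so $K_s$ is even.

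Finally, $\mathcal I^+$ is compact because the state space of $\mathfrak A$ is compact and the defining conditions are closed. ∎

## 6. When fermions can be removed

We use Majorana loop operators, as in [BK]. A *mode* is the graded space $\mathbb C^{1|1}$, whose even basis vector is the *vacuum*. The two off-diagonal Pauli matrices are its *Majorana operators*. On a graded tensor product of modes, distinct Majorana operators anticommute.

Let $C$ be a cycle of the source–party incidence graph. Put a mode on each source of $C$, and give its two Majorana operators to the two adjacent parties on $C$. Each party $v$ on $C$ receives two operators $\gamma,\gamma'$ and forms $O^v_C=\pm i\gamma\gamma'$. These are commuting even self-adjoint unitaries. Their product is, up to sign, the total parity of the modes. We choose the signs so that
$$\prod_{v\in C}\hat O^v_C\ \text{ fixes the vacuum.}\tag{7}$$

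The cycle space $\mathcal Z$ of the incidence graph consists of the vectors $d=(d_v)\in\bigoplus_v\mathbb F_2^{S_v}$ that have even weight at every party and every source. We regard a cycle $C$ as such a vector $(C_v)$.

**Proposition 9.** *Suppose that $\mathcal Z$ is spanned by a set $\mathcal B$ of cycles such that, for each party $v$, the vectors $C_v$ of the cycles $C\in\mathcal B$ through $v$ are linearly independent. Then $\mathcal F=\mathcal Q$.*

*Proof.* Take a fermionic model. Add separate modes for each $C\in\mathcal B$, as above. Let $N_s$ be the space of modes added at $s$, and $\varphi$ the total vacuum. All the $O^v_C$ commute, since different cycles use different modes.

Let $L_v$ be the span of the $C_v$. By independence, $C_v\mapsto O^v_C$ extends to a representation $\delta\mapsto O^v_\delta$ of $L_v$. By (7),
$$\prod_v\hat O^v_{d_v}\,\varphi=\varphi\qquad(d\in\mathcal Z).$$

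Decompose each POVM element as $E^v=\sum_\delta E^v_\delta$, where $E^v_\delta$ changes the parity of $K_s$ by $\delta_s$. Only $\delta$ of even weight occur. Define
$$F^v=\sum_{\delta\in L_v}E^v_\delta\otimes O^v_\delta\qquad\text{on}\quad K_{S_v}\otimes N_{S_v}\cong\bigotimes_{s\in S_v}(K_s\otimes N_s),$$
where the identification uses graded flips.

*The $F^v$ form POVMs.* On a joint eigenspace of the $O^v_\delta$, with character $\chi$, the operator $F^v$ equals $\sum_{\delta\in L_v}\chi(\delta)E^v_\delta$. This is an average of conjugates of $E^v$ by products of parity operators. So $E^v\mapsto F^v$ is positive and unital.

*Different parties commute.* Let $\delta,\delta'$ have even weight and be supported in $S_v,S_{v'}$ respectively. Since $|S_v\cap S_{v'}|\le1$, the sum $\delta+\delta'\in\mathbb F_2^S$ determines both. The homogeneous components of $[\hat E^v,\hat E^{v'}]=0$ are therefore the individual commutators $[\hat E^v_\delta,\hat E^{v'}_{\delta'}]$. These all vanish, so $\hat F^v$ and $\hat F^{v'}$ commute.

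*The correlation is unchanged.* The new correlation is
$$\sum_{d:\ d_v\in L_v}\Big\langle\psi,\prod_v\hat E^v_{d_v}\psi\Big\rangle\Big\langle\varphi,\prod_v\hat O^v_{d_v}\varphi\Big\rangle.$$
The first factor vanishes unless $d\in\mathcal Z$, because each $\psi_s$ is even. Every $d\in\mathcal Z$ occurs in the sum, with second factor $1$. So the sum equals $p$.

Each $F^v$ preserves the parity of every factor $K_s\otimes N_s$. The signs in its extension therefore cancel, and we may forget the gradings. Lemma 4(a) finishes the proof. ∎

For the triangle, or any ring, take $\mathcal B$ to be the single cycle. With Theorem 2 this gives $\mathcal I=\mathcal Q$. Taking $\mathcal B=\varnothing$ recovers completeness of inflation on trees [XKR].

The next lemma completes the "if" direction of Theorem 1.

**Lemma 10.** *In a graph with no tripod, the set of chordless cycles satisfies the hypothesis of Proposition 9.*

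*Proof.* Chordless cycles span the cycle space, since a cycle can be split along a chord.

Let $C$ be a chordless cycle and $B$ a component of the graph with the vertices of $C$ removed. Let $N(B)$ be the set of neighbours of $B$ on $C$. We claim that $N(B)$ is a clique with at most two vertices.

Otherwise $N(B)$ contains a set $T$ that is either a nonadjacent pair or the whole of a triangle $C$. Take a minimal connected $B'\subset B$ containing a neighbour of each vertex of $T$. Choose $b\in B'$ with $B'-b$ connected or empty. By minimality, some $u\in T$ has $b$ as its only neighbour in $B'$.

Let $u',u''$ be the neighbours of $u$ on $C$. Going through $B'$, and then along $C$ if necessary, gives a path from $b$ to $u'$ whose interior avoids $u$ and all neighbours of $u$. A shortest such path forms a chordless cycle with $u$. The same holds for $u''$. So $ub,uu',uu''$ form a tripod, a contradiction. This proves the claim.

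Every chordless cycle $C'\ne C$ meets some component $B$. It lies in $B\cup N(B)$, since otherwise it would contain two nonconsecutive vertices of the clique $N(B)$.

Suppose now that the vectors $C_u$ are dependent at some vertex $u$. A minimal dependence consists of distinct chordless cycles $C^1,\dots,C^k$, with $k\ge2$, and distinct neighbours $y_1,\dots,y_k$ of $u$, such that $C^i$ contains the path $y_i\,u\,y_{i+1}$ (indices mod $k$). Take $C=C^1$. The vertices $y_3,\dots,y_k$ are not on $C$. Hence $C^2,\dots,C^k$ all lie in $B\cup N(B)$ for a single $B$. Then $N(B)$ contains $u,y_1,y_2$, contrary to the claim. ∎

## 7. A tripod makes the hierarchy incomplete

We need a rigidity lemma, in the spirit of the triangle self-tests of [SBB].

**Lemma 11.** *In a quantum model on a graph, let $C$ be a chordless cycle through $u$, with edges $e,f$ at $u$. Suppose that the parties $v$ on $C$ have self-adjoint unitaries $O^v$ with $\prod_vO^v\psi=\psi$. Then*
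$$O^u\psi=\xi_e\otimes\xi_f\otimes\bigotimes_{s\ne e,f}\psi_s$$
*for some unit vectors $\xi_e,\xi_f$.*

*Proof.* Divide the edges into three blocks: $\{e\}$, the other edges at $u$, and the rest. Let $A=O^u$. Let $B$ be the unitary at the other end of $e$, and $D$ the product of the remaining unitaries. They act on blocks $(1,2)$, $(1,3)$ and $(2,3)$ respectively.

Take two copies of each block, with product vector $\Psi$. We get operators $A^{ij},B^{ik},D^{jk}$ for $i,j,k\in\{1,2\}$. Different letters commute, and $A^{ij}\Psi=B^{ik}D^{jk}\Psi$ for either value of $k$. Consider
$$\Xi=A^{12}A^{21}A^{11}A^{22}\Psi.$$
Replace the $A$'s one at a time, starting from the right.

If we always take $k=i$, the $B$'s multiply to $B^{22}B^{11}B^{22}B^{11}=1$. Thus $\Xi$ has the original vectors as tensor factors on both copies of block 1. If we always take $k=j$, the $D$'s cancel, and the same holds for block 2. It holds trivially for block 3. Hence $\Xi=\theta\Psi$ with $|\theta|=1$.

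On the other hand,
$$\theta=\langle A^{21}A^{12}\Psi,A^{11}A^{22}\Psi\rangle=\operatorname{Tr}\rho^2,$$
where $\rho$ is the reduced state of $A\psi$ on $K_e$. So $\rho$ is pure.

Since $C$ is chordless, $e$ and $f$ are the only edges on which both $A$ and $BD$ act. Thus $A\psi=BD\psi$ has the factor $\psi_s$ on every other edge. ∎

**The correlation.** Let $e_1,e_2,e_3$ be a tripod at $u$. Let $C_j$ be a chordless cycle containing the two edges other than $e_j$. Let $y$ be the other end of $e_1$.

Put one mode in its vacuum on every edge, and give one Majorana operator to each end. This time the three cycles use the same modes. Also put a maximally entangled pair of even qubits on $e_1$.

Party $u$ has two commuting triples of Pauli operators. One is
$$\sigma_1=-i\gamma_2\gamma_3,\qquad\sigma_2=-i\gamma_3\gamma_1,\qquad\sigma_3=-i\gamma_1\gamma_2,$$
where $\gamma_j$ comes from $e_j$. The other is $\tau_1,\tau_2,\tau_3$, on its qubit. Choose the signs in (7) so that $O^u_{C_j}=\sigma_j$, and put $O^v_{C_j}=1$ for $v$ not on $C_j$. Party $y$ has the transposed qubit operators $\tau_k'$, so that $\tau_k\tau_k'\psi=\psi$.

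The measurements are as follows.

- Party $u$ has nine inputs $jk$, on which it measures $\sigma_j$ and $\tau_k$.
- Party $u$ has two more inputs, on which it measures the commuting triples $(\sigma_1\tau_1,\sigma_2\tau_2,\sigma_3\tau_3)$ and $(\sigma_1\tau_2,\sigma_2\tau_1,\sigma_3\tau_3)$. Their products are $-1$ and $+1$, as in the Mermin–Peres square [Me].
- Party $y$, on input $jk$, measures $O^y_{C_j}$ and $\tau'_k$.
- Every other party $v$, on input $j$, measures $O^v_{C_j}$.

This defines a correlation $p\in\mathcal F=\mathcal I$.

**Proposition 12.** $p\notin\mathcal Q$.

*Proof.* Suppose that $p$ has a quantum model, which we may take to be projective. Each output bit then defines a self-adjoint unitary. Let $M=\overline\bigotimes_{e\ni u}M_{e,u}$, and let $q$ be the projection onto $\overline{M'\psi}$. This is the support of the product state on $M$, so $q=\bigotimes_eq_e$ with $q_e\in M_{e,u}$. The vector $\psi$ is separating for $qMq$.

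*Relations at $u$.* Label each of $u$'s unitaries by the ideal observable $\sigma_j$, $\tau_k$ or $\sigma_j\tau_k$ that it represents. Give the label $\sigma_j\tau_k$ also to the product of the two bits on input $jk$. The perfect correlations in $p$ show that each labelled unitary $U$ satisfies $U\psi=W\psi$. Here $W\in M'$ is a product of other parties' unitaries, and can be chosen to depend only on the label.

It follows that $U$ preserves $\overline{M'\psi}$, so it commutes with $q$. Moreover, $Uq$ depends only on the label. We obtain self-adjoint unitaries of $qMq$, again denoted $\sigma_j$ and $\tau_k$, such that every $\sigma_j$ commutes with every $\tau_k$. The two triples give
$$\sigma_2\sigma_1\sigma_3\,\tau_2\tau_1\tau_3=-q,\qquad\sigma_1\sigma_2\sigma_3\,\tau_2\tau_1\tau_3=q.$$
Therefore
$$\sigma_1\sigma_2=-\sigma_2\sigma_1,\qquad\sigma_1\sigma_2\sigma_3=\tau_3\tau_1\tau_2.\tag{8}$$

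*Product form.* Let $T$ be a unitary of $qMq$ such that $T\psi$ is a product of unit vectors $\xi_e$, with $\xi_e=\psi_e$ on edges not at $u$. For $e\ni u$, apply the functionals $\langle\xi_f,\,\cdot\,\psi_f\rangle$ to all the other tensor factors of $T$. This gives $t_e\in q_eM_{e,u}q_e$ with $t_e\psi_e=\xi_e$. Since $\psi$ is separating, $T=\bigotimes_et_e$. Each $t_e$ is invertible, and it is scalar if $\xi_e=\psi_e$.

Lemma 11 shows that this applies to each $\sigma_j$. It also applies to each $\tau_k$. Indeed, $\tau_k\psi$ is obtained from $\psi$ by a unitary of $y$, so it differs from $\psi$ only on $e_1$. Displaying the factors on $e_1,e_2,e_3$, we get
$$\sigma_1=1\otimes b\otimes c,\qquad\sigma_2=a\otimes1\otimes c',\qquad\sigma_3=a'\otimes b'\otimes1,\qquad\tau_k=t_k\otimes1\otimes1.$$
The second relation in (8) forces $cc'$ to be a nonzero scalar. Then $c$ and $c'$ commute, and so do $\sigma_1$ and $\sigma_2$. This contradicts the first relation in (8). ∎

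Thus $\mathcal I\ne\mathcal Q$ on every graph with a tripod, for the inputs and outputs above. This completes the proof of Theorem 1.
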